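\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qn}[theorem]{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ball}{{\mathbb B}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\Sym}{{\mathfrak S}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ep}{\varepsilon}
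\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Simple Connectivity and K\"ahler Groups]{Simple Connectivity, K\"ahler Groups\\ and Complex Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a simply connected smooth complex projective surface, defined over a number field, which has a Galois conjugate with infinite fundamental group. Thus simple connectivity is not an algebraic property of smooth projective varieties.

We also show that no algorithm decides, from its equations, whether a smooth projective surface is simply connected. It follows that the homeomorphism problem for these surfaces is unsolvable.

Both results come from one construction. It attaches to certain quotients $R$ of group algebras a K\"ahler group which is trivial exactly when $R=0$.
\end{abstract}

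\maketitle

\tableofcontents

\section{Introduction}

Let $S$ be a smooth complex projective surface and $\tau$ an automorphism of the field $\C$. Applying $\tau$ to the equations of $S$ gives the conjugate surface $S^\tau$. The groups $\pi_1(S)$ and $\pi_1(S^\tau)$ are K\"ahler groups with the same profinite completion, the algebraic fundamental group. Serre \cite{serre} discovered that they need not be isomorphic. We show that one of them can be trivial while the other is infinite, and that triviality cannot be decided from the equations.

We use the following set-up. A {\it germ} in a smooth quasi-projective variety $U$ is a morphism $C\setminus\{p\}\longrightarrow U$, where $p$ is a point on a smooth algebraic curve $C$. A small positive circle around $p$ defines a conjugacy class in $\pi_1(U)$. Its elements are called {\it loops at infinity}, and we denote a germ and its loop by the same letter. A {\it datum} $\bU=(U,d,e,\cA,\cB)$ consists of such a variety $U$, an odd integer $d\geq 3$, a positive multiple $e$ of $d$, and finite sets of germs $\cA$ and $\cB$. Put $\nu(t)=1+t+\cdots+t^{d-1}$ and
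$$
\pi(\bU)=\pi_1(U)/\nc{g^e,\ a,\ b^d},\qquad R(\bU)=\F_3[\pi(\bU)]/(\nu(b)).
$$
Here $g$ runs over all loops at infinity, $a$ over $\cA$ and $b$ over $\cB$, and the ideal is two-sided. Everything rests on the next statement, proved in Section \ref{sec-kahler}.

\begin{prop}\label{tech}
For every datum $\bU$ there is a smooth projective surface $S$ with the following properties.
\begin{enumerate}
\item[(i)] $S$ is simply connected if and only if $R(\bU)=0$.
\item[(ii)] If $\pi_1(S)$ has a non-trivial finite quotient, then $R(\bU)$ has a non-zero finite module.
\end{enumerate}
Given $\tau\in{\rm Aut}(\C)$, one can choose $S$ so that {\rm (i)} and {\rm (ii)} also hold for $S^\tau$ and $\bU^\tau$. If $\bU$ is defined over $\Qbar$, this can be done with $S$ defined over $\Qbar$. Moreover, an algorithm computes a surface over $\Qbar$ satisfying {\rm (i)} and {\rm (ii)} from any datum over $\Qbar$.
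\end{prop}

We apply this to a triangle of totally geodesic curves in a ball quotient and obtain the first main result (see Theorem \ref{main1}).

\begin{theorem}\label{main1i}
There are a smooth projective surface $S$ defined over a number field and an automorphism $\tau$ of $\C$ such that $S$ is simply connected and $\pi_1(S^\tau)$ is infinite.
\end{theorem}

Arrangements of elliptic curves in an abelian surface give the second (see Theorem \ref{main2}). In algorithmic statements, $\Qbar$ is a fixed subfield of $\C$.

\begin{theorem}\label{main2i}
No algorithm decides whether a smooth projective surface, given by equations over $\Qbar$, is simply connected. This remains true for the class of surfaces with trivial algebraic fundamental group.
\end{theorem}

Markov \cite{markov} proved that closed $4$-manifolds cannot be classified algorithmically. His proof depends on realizing every finitely presented group, and this is impossible with K\"ahler manifolds \cite{abckt}. The conclusion holds nevertheless (see Theorem \ref{homeo}).

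\begin{theorem}\label{main3i}
No algorithm decides whether two smooth projective surfaces over $\Qbar$ are homeomorphic.
\end{theorem}

Many conjugate varieties with non-isomorphic fundamental groups have been found since Serre's; see for instance Milne and Suh \cite{ms}. As long as the groups are residually finite, simple connectivity is both invariant under conjugation and decidable. Toledo \cite{toledo} gave the first K\"ahler groups that are not residually finite. Very recently Hu and Wu \cite{hw} found infinite K\"ahler groups with no non-trivial finite quotient, answering a question of Koll\'ar and Poonen. The group $\pi_1(S^\tau)$ of Theorem \ref{main1i} is necessarily of this kind. Our proof does not use \cite{hw}, and to our knowledge no such variety was known to have a simply connected conjugate. For singular projective varieties, undecidability is clear, since every finitely presented group occurs \cite{kk}.

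Our starting point is the work of Biswas, Mj and Seshadri \cite{bms} on exact sequences
$$
1\longrightarrow N\longrightarrow G\longrightarrow Q\longrightarrow 1
$$
with $G$ K\"ahler, and on what the asymptotic geometry of a K\"ahler group can detect. Most constructions of exotic K\"ahler groups produce an extension in which $Q$ is a lattice or a surface group and the exotic behavior lies in $N$. The main difficulty for us is that $Q$ keeps $G$ infinite whatever happens to $N$. Proposition \ref{tech} removes this difficulty. For example, when $\cB=\{b\}$ and $3\nmid d$, it turns the triviality of the one element $b\in\pi(\bU)$ into the triviality of a whole K\"ahler group.

The proofs draw on three earlier ideas. \\
(1) K\"ahler groups can be made by killing powers of Dehn twists, as in Bogomolov--Katzarkov \cite{bk}, Aramayona--Funar \cite{af} and Eyssidieux--Funar \cite{ef}. \\
(2) By Assion \cite{assion}, cubes of half twists together with one relation on five strands turn braid groups into symplectic groups over $\F_3$. Our relations are modeled on his, although we do not use his theorem. \\
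(3) Greenfeld and Tao \cite{gt}, building on work of Aanderaa and Lewis, proved that certain Sudoku puzzles are undecidable. We use their theorem as it stands. Our way of recording constraints with a central element resembles the solution groups of \cite{slofstra}.

\section{K\"ahler Groups}\label{sec-kahler}

Varieties are irreducible, and modules are unital. The word {\it general} refers to a non-empty Zariski open set of parameters.

\subsection{Weighted Pairs}
We need two classical results.

\begin{theorem}[{\cite[Part II, 1.2 and 5.1]{gm}}]\label{lef}
Let $U$ be a smooth locally closed subvariety of a projective space, with $\dim U\geq 3$. A general hyperplane section of $U$ is connected, and its inclusion induces an isomorphism on $\pi_1$.
\end{theorem}

\begin{theorem}[{\cite[4.1.1]{deligne}}]\label{fixed}
Let $X\longrightarrow A$ be a surjective morphism of smooth projective varieties, smooth over a Zariski open set $A^0$. Every $\pi_1(A^0)$-invariant rational cohomology class of a fiber over $A^0$ extends to $X$.
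\end{theorem}

Positive powers of loops at infinity, their images under morphisms, and their closed lifts to finite \'etale covers are again loops at infinity. Suppose that $U=X\setminus D$, where $X$ is smooth projective and $D=\bigcup D_j$ is a simple normal crossing divisor. Then the meridian $g_j$ of $D_j$ is a loop at infinity. Conversely, every loop at infinity is a product of powers of commuting meridians.

A {\it weighted pair} is such a pair $(X,D)$ with $\dim X\geq 2$, together with weights $m_j\geq 1$ and a set $J$ of indices such that $m_j=d$ for $j\in J$. Its group and its ring are
$$
\pi=\pi_1(U)/\nc{g_j^{m_j}},\qquad R=\F_3[\pi]/(\nu(g_j):j\in J).
$$

\begin{lemma}\label{pair}
Every datum has the same group and ring as some weighted pair. If $\cB$ is empty, one can take $J$ empty.
\end{lemma}

\begin{proof}
Replace $U$ by $U\times\PP^2$. Replace each germ $\gamma$ by $(\gamma,u)$, where $u:C\longrightarrow\PP^2$ is an immersion at $p$ and the points $u(p)$ are distinct for distinct germs. The group and ring are unchanged. In a simple normal crossing compactification, the germs now extend to smooth arcs with distinct centers.

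Blow up the center of an arc, add the exceptional divisor to $D$, and repeat. The arc is always transverse to the newest exceptional divisor, while its positive orders of contact with the older components drop by one. Eventually each germ is a meridian of a component of its own. Give this component weight $1$ if the germ is in $\cA$. Give it weight $d$, and put its index in $J$, if the germ is in $\cB$. Give all other components weight $e$. Since $d$ divides $e$, these relations kill the $e$-th power of every loop at infinity.
\end{proof}

The next lemma removes the first Betti number. The vanishing of $b_1$ in its proof goes back to Koizumi \cite{koizumi}.

\begin{lemma}\label{alb}
For every weighted pair with ring $R$, there is a weighted pair $(X^+,D^+)$ with ring $R^+$ such that $b_1(X^+)=0$, there is a unital homomorphism $R\longrightarrow R^+$, and $R^+\neq0$ if $R\neq 0$.
\end{lemma}

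\begin{proof}
Let $a:X\longrightarrow A$ be the Albanese map. We may assume $q=\dim A>0$. Define $s_k:X^k\longrightarrow A$ by $s_k(x)=\sum a(x_i)$.

We claim that for all large $k$ the map $s_k$ has a continuous section with values in $U^k$. Choose loops in $U$ which map to a basis of $H_1(A,\Z)$. Their product is a map $\lambda:A\cong(S^1)^{2q}\longrightarrow U^{2q}$ with $s_{2q}\circ\lambda$ homotopic to the identity. So $t-s_{2q}(\lambda(t))=\exp\beta(t)$ for a continuous map $\beta:A\longrightarrow\C^q$. As $a^*$ is injective on holomorphic $1$-forms, $s_q$ is a submersion at some $y\in U^q$. Hence there is a continuous map $\eta$ from a ball around $0\in\C^q$ to $U^q$ with $s_q(\eta(z))=s_q(y)+\exp z$. For large $r$, take $\lambda(t)$ followed by $r$ copies of $\eta(\beta(t)/r)$. This tuple has sum $t+rs_q(y)$. Appending constant coordinates and translating $t$ proves the claim. In particular, $s_k$ is onto and its Stein factorization has degree one, so its fibers are connected.

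Put $n=2k$ and let $F=s_n^{-1}(c)$ be a general fiber. The projection of $F$ to the last $k$ factors is the pullback of $s_k$ along $c-s_k$, and the latter map has a section. So the restriction of a class $\xi\in H^1(F,\Q)$ to a general fiber of this projection is invariant under the whole monodromy group of $s_k$. By Theorem \ref{fixed}, we can subtract from $\xi$ a class coming from the first $k$ factors so that the restriction vanishes. What remains comes from the last $k$ factors. Thus $H^1(X^n,\Q)\longrightarrow H^1(F,\Q)$ is onto. The invariants of the symmetric group $\Sym_n$ in the source form $s_n^*H^1(A,\Q)$, which restricts to zero. Hence $F$ has no non-zero invariant holomorphic $1$-form, and every resolution of $F/\Sym_n$ has $b_1=0$.

The divisors $\{x_i\in D_j\}$ cut out a simple normal crossing divisor on $F$, and the diagonals meet $F$ in codimension at least two. Let $F_0$ be $F\cap U^n$ with the diagonals removed. Choose a resolution $X^+$ of $F/\Sym_n$ containing $U^+=F_0/\Sym_n$ as the complement of a simple normal crossing divisor $D^+$. A component of $D^+$ which comes from a component of $F\cap\{x_i\in D_j\}$ receives weight $m_j$, and belongs to $J^+$ when $j\in J$. All other components receive weight $n!\prod m_j$. Let $\pi^+$ be the resulting group.

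Consider the natural map $\pi_1(U^+)\longrightarrow\pi^n\rtimes\Sym_n$. A meridian of the first kind goes to a conjugate of $(g_j,1,\ldots,1)$. The $n!$-th power of any meridian goes to a tuple of loops at infinity of $U$. So the map factors through $\pi^+$, and $V^{\otimes n}$ is an $R^+$-module for every $R$-module $V$. Thus $R\neq0$ implies $R^+\neq0$.

Finally, let $\kappa:A\longrightarrow U^{n-1}$ be a section of $s_{n-1}$. The continuous map $x\longmapsto(x,\kappa(c-a(x)))$ from $X$ to $F$ sends $U$ into $F\cap U^n$, which has the same fundamental group as $F_0$. It sends $g_j$ to a meridian of a component of $F\cap\{x_1\in D_j\}$. Therefore it induces $\pi\longrightarrow\pi^+$ and $R\longrightarrow R^+$.
\end{proof}

For empty $J$, the following is the known fact that projective orbifold groups are projective (see the realization lemma in \cite{hw}).

\begin{lemma}\label{surface}
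For every weighted pair there is a projective surface $Z$, all of whose singular points have the form $uv=z^d$, with $\pi_1(Z_{\rm reg})\cong\pi$. At each singular point, a generator of the local group $\Z/d$ maps to a conjugate of $g_j$ for some $j\in J$, and every $j\in J$ occurs. If $J$ is empty, $Z$ is smooth.
\end{lemma}

\begin{proof}
Put $k_j=1$ for $j\in J$ and $k_j=2$ otherwise. After multiplying $X$ by a projective space, we may assume that $\dim X$ exceeds the number of equations in \eqref{eqs} by at least two. Let $f_j$ be a section defining $D_j$. Choose $L_j$ so that $L_j$ and $L_j^{m_j}(-D_j)$ are very ample. Take a general $k_j$-tuple $b_j$ of sections of $L_j$. For each monomial $P$ of degree $m_j$ in $k_j$ variables, take a general section $a_{j,P}$ of $L_j^{m_j}(-D_j)$. Define $Z^0\subset U$ by
\begin{equation}\label{eqs}
f_j\,a_{j,P}=P(b_j)\qquad\text{for all }j,P,
\end{equation}
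and by enough general hyperplanes to make it a surface. Each equation defines a general member of a linear system which embeds $U$. So $\pi_1(Z^0)=\pi_1(U)$ by Theorem \ref{lef}. Let $Z$ be the closure of $Z^0$.

View all the chosen sections as one section of a sum $\cE$ of very ample line bundles. The same equations, written in the fiber coordinates, define a subvariety of $\cE|_U$. Let $\Omega$ be its closure in $\cE$. The $f_j$ vanishing at a point are part of a coordinate system there. So $\Omega$ is locally the product of a manifold with quotients of $\C\times\C^{k_j}$ by the action $(z,y)\longmapsto(\omega z,\omega^{-1}y)$ of the $m_j$-th roots of unity. These quotients are embedded by their invariants
$$
f_j=z^{m_j},\qquad b_j=zy,\qquad a_{j,P}=P(y).
$$
Stratify $\Omega$ by the divisors $z=0$ and by the origins of these factors. The origin of the $j$-th factor has codimension $1+k_j$.

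A general section of $\cE$ is transverse to all strata. Hence $Z$ is the inverse image of $\Omega$ and misses the strata of codimension at least three. It meets each stratum of codimension at most two. Indeed, sections of $\cE$ realize all $1$-jets, so some section meets the given stratum transversally, and this persists under perturbation.

It follows that the singular points of $Z$ are those of the form $f_ja_j=b_j^d$ with $j\in J$, and that every $j\in J$ occurs. The loop on which $f_j$ winds once and $a_j=b_j=0$ generates the local group and maps to $g_j$. Moreover, every $D_j$ meets $Z$ in a curve, and $f_j$ vanishes to order $m_j$ along each component of it. Passing from $Z^0$ to $Z_{\rm reg}$ therefore imposes exactly the relations $g_j^{m_j}=1$.
\end{proof}

\subsection{Pencils and Braids}\label{sec-braids}
Until the end of Section \ref{sec-upper}, we fix a weighted pair with $b_1(X)=0$. Thus the abelianization of $\pi$ is finite.

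Take $Z$ from Lemma \ref{surface} and blow up the base points of a general pencil in a sufficiently ample linear system. We get a fibration $\cY\longrightarrow\PP^1$ with a section, whose smooth fiber $Y$ has genus at least two. Each singular fiber is irreducible and has a single node. By the Morse lemma with a parameter, the fibration is $uv=t^{n_i}$ near the $i$-th node. Here $n_i=d$ at the singular points of $Z$, and $n_i=1$ at the other nodes.

Let $B\subset\PP^1$ be the set of regular values, and let $\mu_i$ be standard generators of $\pi_1(B)$. The monodromy of $\mu_i$ is $T_{\delta_i}^{n_i}$, where $T_{\delta_i}$ is the Dehn twist along the non-separating vanishing cycle $\delta_i\subset Y$. This cycle generates the local group $\Z/n_i$. Van Kampen's theorem gives, as for an ordinary Lefschetz pencil,
\begin{equation}\label{pres}
\pi=\pi_1(Y)/\nc{\delta_i^{n_i}},\qquad R=\F_3[\pi]/(\nu(\delta_i):n_i=d).
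\end{equation}

Fix a set $\Delta\subset Y$ of six marked points. Let $\cC\longrightarrow B$ be the variety of unordered sets of six distinct points in a fiber. By the Birman exact sequence \cite{fm}, the braid group $\Br$ of $Y$ on six strands is the kernel of $\Mod(Y,\Delta)\longrightarrow\Mod(Y)$. Consequently
$$
\pi_1(\cC)=\Mod(Y,\Delta)\times_{\Mod(Y)}\pi_1(B).
$$
The half twists along arcs joining two marked points generate a normal subgroup of $\Br$. The quotient is the fundamental group of the sixth symmetric power of $Y$, namely $H_1(Y,\Z)$.

Fix a character $\ep:\pi_1(Y\setminus\Delta)\longrightarrow\{\pm1\}$ which is $-1$ around each marked point. A closed curve is {\it even} or {\it odd} according to the value of $\ep$. The group $\Br$ permutes the characters of this kind through a simply transitive action of $H_1(Y,\Z/2)$. Let $M\longrightarrow\cC$ be the finite \'etale cover given by the stabilizer of $\ep$. Algebraically, $M$ parametrizes a point of $\cC$ with a square root of the associated line bundle of degree six. Note that $\pi_1(M)$ maps onto $\pi_1(B)$, and that $\Br\cap\,\pi_1(M)$ is the inverse image of $2H_1(Y,\Z)$.

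A {\it $k$-curve} is the boundary of a disk in $Y$ containing exactly $k$ marked points. For a simple closed curve $c\subset Y\setminus\Delta$ which is isotopic in $Y$ to $\delta_i$, put
$$
h_{i,c}=(T_c^{n_i},\mu_i)\in\pi_1(\cC).
$$
As $n_i$ is odd and $c$ is non-separating, $h_{i,c}$ lies in $\pi_1(M)$ exactly when $c$ is even. Both parities occur for each $i$, since $c$ can be slid across a marked point. Let $G$ be the quotient of $\pi_1(M)$ by the following elements:
\begin{enumerate}
\item[(R1)] $\sigma^3$ for half twists $\sigma$; $T_c^2$ for $3$-curves and $5$-curves $c$; and $T_c^3$ for $4$-curves $c$;
\item[(R2)] $h_{i,c}^2$ for odd $c$; $h_{i,c}^3$ for even $c$; and $h_{i,c}$ for even $c$ when $n_i=d$;
\item[(R3)] $g^{360d}$ for all loops at infinity $g$ of $M$.
\end{enumerate}

\begin{lemma}\label{projective}
The group $G$ is the fundamental group of a smooth projective surface.
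\end{lemma}

\begin{proof}
Consider three kinds of germs in $\cC$. In the first, two points of a fixed fiber have local coordinates $\pm\sqrt t$. In the second, $k$ points have local coordinates $tz_1,\ldots,tz_k$, with distinct $z_l$ and $k\in\{3,4,5\}$. In both cases the other points stay fixed. In the third, we follow six \'etale local sections of $\cY\longrightarrow\PP^1$ through distinct smooth points of the $i$-th singular fiber. The loops of these germs are a half twist, a twist along a $k$-curve, and some $h_{i,c}$.

All half twists are conjugate under $\Br$, and so are all twists along $k$-curves for a given $k$. The same holds for the $h_{i,c}$ with $i$ fixed. Indeed, after an ambient isotopy of $Y$ taking $c$ to $c'$, the marked points can be moved back to $\Delta$ within the connected surface $Y\setminus c'$. Since $\pi_1(\cC)=\pi_1(M)\Br$, the conjugacy classes in (R1) and (R2) are exactly the prescribed powers of the finitely many lifts of these germs to $M$. For the third kind, a lift is unramified when $c$ is even and has ramification index two when $c$ is odd.

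Thus $G$ is the group of a datum on $M$ with $e=360d$ and $\cB$ empty. Apply Lemmas \ref{pair} and \ref{surface}.
\end{proof}

\begin{lemma}\label{comm}
The subgroup $[G,G]$ is generated by the half twists and has finite index.
\end{lemma}

\begin{proof}
The twist along a $5$-curve is $(\sigma_1\sigma_2\sigma_3\sigma_4)^5$ in standard generators. Hence in an abelian quotient of $G$ every half twist satisfies $\sigma^3=\sigma^{40}=1$, and is trivial.

Let $\overline G$ be the quotient of $G$ by the half twists. The image of $\Br\cap\,\pi_1(M)$ in $\overline G$ is a quotient of $2H_1(Y,\Z)$. Dividing further by this image gives a quotient of $\pi_1(B)$ in which $\mu_i^2=\mu_i^3=1$ for all $i$, that is, the trivial group. So $\overline G$ is a quotient of $2H_1(Y,\Z)$. Being abelian, it is even a quotient of the monodromy coinvariants of $2H_1(Y,\Z)\cong H_1(Y,\Z)$. These coinvariants form the group $H_1(Y,\Z)/\langle n_i\delta_i\rangle$, which is the finite abelianization of $\pi$.
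\end{proof}

\subsection{From Modules to Half Twists}

\begin{prop}\label{lower}
If $R\neq0$, then some half twist is non-trivial in $G$.
\end{prop}

\begin{proof}
Let $V$ be a non-zero $R$-module, and let $\phi:\pi_1(Y\setminus\Delta)\longrightarrow\pi$ be the natural map. Let $\cH$ be the set of conjugacy classes of homomorphisms
$$
\theta:\pi_1(Y\setminus\Delta)\longrightarrow V\rtimes(\pi\times\{\pm1\})
$$
whose projection to $\pi\times\{\pm1\}$ is conjugate to $(\phi,\ep)$. Recall that $T_c^k$ fixes the conjugacy class of any homomorphism that kills $c^k$. In particular the monodromy of the pencil fixes the class of $\phi$. So $\pi_1(M)$ acts on $\cH$ through $\Mod(Y,\Delta)$. We show that this action factors through $G$.

An element $(v,1,-1)$ has order two, and an element $(v,1,1)$ has order dividing three. Suppose that $\phi(c)^n=1$ with $n$ odd. Then $\theta(c)^{2n}=1$ if $c$ is odd, and $\theta(c)^{3n}=1$ if $c$ is even. If $c$ is even and isotopic to $\delta_i$ with $n_i=d$, then $\theta(c)=(v,g,1)$ satisfies $\theta(c)^d=(\nu(g)v,1,1)=1$. This deals with (R2) and with the Dehn twists in (R1). A half twist changes the translation parts at two adjacent marked points by $(v,v')\longmapsto(2v-v',v)$, and the cube of this map is the identity.

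Next take a germ in $M$ with loop $g$. After a base change of degree $60$, the six points become sections of a family of curves over a punctured disk. Without the sections, the family extends to a stable one, pulled back from $\cY$. With the sections, it therefore extends to a stable pointed family by inserting rational components \cite{knudsen}. So $g^{60}$ acts as a product of powers of twists along disjoint curves $c$. Each $c$ lies in a disk of the nearby fiber, or in the annulus around a vanishing cycle of $\cY$. Hence $\phi(c)^d=1$ and $\theta(c)^{6d}=1$. This deals with (R3).

Finally, choose a disk containing $\Delta$, with standard loops $y_1,\ldots,y_6$, and choose $u\neq0$ in $V$. Define $\theta$ to be $(0,\phi,\ep)$ outside the disk. Put $\theta(y_l)=(v_l,1,-1)$ with $(v_1,\ldots,v_6)=(u,0,0,u,0,0)$. This is consistent, because the alternating sum of the $v_l$ is zero. The equality $\theta(y_2)=\theta(y_3)$ is invariant under conjugation, and it is destroyed by the half twist exchanging the first two points.
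\end{proof}

\subsection{From Half Twists to Modules}\label{sec-upper}
For the converse we use an elementary fact about surfaces.

\begin{lemma}\label{lasso}
Let $Y_1$ be a compact oriented surface with a base point $*$ on its boundary, and let $p$ be an interior point. For a path $a$ from $*$ to $p$, let $v(a)$ be the loop which follows $a$, goes once positively around $p$, and returns. The kernel of $\pi_1(Y_1\setminus\{p\})\longrightarrow\pi_1(Y_1)$ is generated by the $v(a)$ with $a$ embedded.
\end{lemma}

\begin{proof}
The kernel is generated by the $v(a)$ with $a$ generically immersed. We induct on the number of double points. Write $a=a_1a_2a_3$, where $a_2$ is the loop at the last double point visited by $a$. Slide the first strand through this point along $a_3$ and over $p$. This gives a path $a'$ with fewer double points. The path $a''=a_1a_3$ also has fewer double points, and $v(a')=v(a'')^{\pm1}v(a)v(a'')^{\mp1}$.
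\end{proof}

\begin{prop}\label{upper}
Let $Q$ be a quotient of $G$ in which some half twist is non-trivial. Then some subquotient of $Q$ is a non-zero $R$-module.
\end{prop}

\begin{proof}
Let $\sigma$ be the given half twist, $\alpha$ its arc, and $p_1,\ldots,p_4$ the other marked points. Collapse $\alpha$ to a point $*$ and put $\Pi=\pi_1(Y\setminus\{p_1,\ldots,p_4\},*)$. The character $\ep$ descends to $\Pi$. By the Birman exact sequence, the braids obtained by moving $\alpha$ while $p_1,\ldots,p_4$ stay fixed form a central extension
$$
1\longrightarrow\langle\sigma\rangle\longrightarrow\Lambda\longrightarrow\Pi\longrightarrow1 .
$$
These braids move two points together, so $\Lambda\subset\pi_1(M)$. Let $\overline\Pi$ be the image of $\Lambda$ in $Q$, divided by the image of $\langle\sigma\rangle$. It is a quotient of $\Pi$. A braid in $\pi_1(M)$ which preserves $\alpha$ normalizes $\Lambda$ and commutes with $\sigma$. Hence its action on $\Pi$ descends to $\overline\Pi$.

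A simple loop $c$ at $*$ lifts to $(T_{c_+}T_{c_-}^{-1})^{\pm1}\in\Lambda$. Here $c_+$ and $c_-$ bound an annulus around $c$ containing $\alpha$, and they have the same parity as $c$. If $c$ is isotopic in $Y$ to $\delta_i$, then $(T_{c_+}T_{c_-}^{-1})^{n_i}=h_{i,c_+}h_{i,c_-}^{-1}$, and the two factors commute. The twist along a $1$-curve is trivial, and the twist along a $2$-curve is the square of a half twist. So (R1) and (R2) give the following relations in $\overline\Pi$, for any $c\in\Pi$ that is freely homotopic to a simple closed curve.
\begin{enumerate}
\item[(a)] If $c$ bounds a disk containing one or three of the $p_l$, then $c^2=1$. If the disk contains two of them, then $c^3=1$.
\item[(b)] Let $c$ be isotopic in $Y$ to $\delta_i$. Then $c^{2n_i}=1$ if $c$ is odd, and $c^{3n_i}=1$ if $c$ is even. If $c$ is even and $n_i=d$, then $c^d=1$.
\end{enumerate}

Choose a disk $E_0$ containing $p_1,\ldots,p_4$, with $*$ on its boundary and with standard loops $x_1,\ldots,x_4$. Let $H\subset\Pi$ be the fundamental group of $Y\setminus{\rm int}\,E_0$. It is free, and its boundary element equals $x_1x_2x_3x_4$. Cut $E_0$ along an arc from $*$ into a disk containing $x_1,x_2$ and a disk containing $x_3,x_4$. Let $\beta$ be an arc joining $p_1$ to $p_2$ in the first disk. Let $Y_1$ be the closure of the complement of the second disk in $Y$. With $v=x_1x_2$, we have $\pi_1(Y_1\setminus\beta)=H*\langle v\rangle$. Define
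$$
W=\langle\,\gamma v\gamma^{-1}:\gamma\in H\,\rangle\subset\overline\Pi .
$$
This is the image of the kernel of $\pi_1(Y_1\setminus\beta)\longrightarrow\pi_1(Y_1)$. We show that $W$ is the required module.

\smallskip

\noindent{\bf Step 1: $W$ is an $\F_3[\pi_1(Y)]$-module.}
By Lemma \ref{lasso}, $W$ is generated by the loops $v(a)$, where $a$ is an embedded arc in $Y_1$ from $*$ to $\beta$. For $l=3,4$, the loop $v(a)x_l$ bounds a disk containing three marked points. So $(v(a)x_l)^2=x_l^2=1$ by (a), and conjugation by $x_l$ inverts $v(a)$. In particular $x_3x_4$ centralizes $W$.

The Dehn twist around $p_1,p_2,p_3$ along the curve $x_1x_2x_3$ fixes $H$ and $x_4$. In $\overline\Pi$ it conjugates $x_1,x_2,x_3$ by the involution $vx_3$. It therefore sends $v$ to $v^{-1}$ and $x_3x_4$ to $v^2x_3x_4$. It preserves $W$, so $v^2$ also centralizes $W$. Since $v^3=1$, the element $v$ is central in $W$, and so are its $H$-conjugates. Hence $W$ is an $\F_3$-vector space, and $x_3,x_4$ act on it as $-1$.

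Let the subgroup $\langle H,v,x_3,x_4\rangle$ of $\Pi$ act on $W$ by conjugation multiplied by $\ep$. Then $v$, $x_3$ and $x_4$ act trivially, and so does the boundary element of $H$. We obtain an action of $\pi_1(Y)$.

\smallskip

\noindent{\bf Step 2: The action factors through $\pi$.}
Represent $\delta_i$ by a simple loop $\delta\in H$. For a suitable orientation of $\delta$, the four loops
$$
\delta,\qquad\delta x_3,\qquad\delta v,\qquad\delta vx_3
$$
are homotopic to simple closed curves, the last three being band sums of $\delta$ with boundaries of disks. All four are isotopic in $Y$ to $\delta_i$. Let $t$ be the operator by which $\delta\in\pi_1(Y)$ acts. One of $\delta$ and $\delta x_3$ is even. Call it $c$. Conjugation by $c$ acts as $t$, and conjugation by the other one acts as $-t$. By (b), $t^{3n_i}=t^{2n_i}=1$. Hence $t^{n_i}=1$, as required by \eqref{pres}.

\smallskip

\noindent{\bf Step 3: The action factors through $R$.}
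Keep this notation and suppose that $n_i=d$. The even one of $\delta v$ and $\delta vx_3$ equals $cv^{\pm1}$ in $\overline\Pi$. By (b), $c^d=(cv^{\pm1})^d=1$. Expanding the second equation gives $\nu(t)v=0$ in $W$.

Let $\gamma\in H$. Moving $\beta$ along a suitable loop in $Y_1$ gives a braid $\psi\in\pi_1(M)$ which preserves $\alpha$ and has the following effect on $H*\langle v\rangle$. It is the identity modulo $\nc{v}$, and it conjugates $v$ by an element congruent to $\gamma$ modulo $\nc{v}$. As $W$ is abelian, $\psi$ induces an automorphism of $W$ which commutes with $H$ and sends $v$ to $\gamma v\gamma^{-1}$. So $\nu(t)$ kills $\gamma v\gamma^{-1}$. These elements span $W$. By \eqref{pres}, $W$ is an $R$-module.

\smallskip

\noindent{\bf Step 4: $W\neq0$.}
Let $c_+$ be the outer curve associated with the simple loop $v$. It is a $4$-curve enclosing $\beta$ and $\alpha$. Choose a chain of four arcs with half twists $\sigma_1,\ldots,\sigma_4$ as follows. The second arc is $\beta$, the fourth is $\alpha$, the third joins them inside $c_+$, and the first joins $p_3$ to the free end of $\beta$.

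Suppose that $v=1$ in $\overline\Pi$. Then $T_{c_+}=\sigma_2^2\sigma_4^k$ in $Q$ for some $k$. The centralizer of $\sigma_3$ in $Q$ contains this element and $\sigma_1$. It therefore contains
$$
\sigma_2^2\sigma_1\sigma_2^{-2}=\sigma_2^{-1}\sigma_1\sigma_2=\sigma_1\sigma_2\sigma_1^{-1},
$$
and so it contains $\sigma_2$. Two commuting elements satisfying the braid relation are equal. Hence $\sigma_2=\sigma_3$, and then all four $\sigma_l$ equal $\sigma$. Now (R1) gives $\sigma^3=\sigma^{40}=1$. So $\sigma=1$ in $Q$, contrary to the hypothesis.
\end{proof}

\subsection{Proof of Proposition \ref{tech}}
Apply Lemmas \ref{pair} and \ref{alb} to $\bU$, and form the group $G$ for the resulting weighted pair, whose ring is $R^+$. Let $S$ be the maximal abelian cover of the surface given by Lemma \ref{projective}. By Lemma \ref{comm}, $S$ is projective and $\pi_1(S)=[G,G]$ is generated by the half twists. By Propositions \ref{lower} and \ref{upper}, this group is trivial exactly when $R^+=0$. By Lemma \ref{alb}, that happens exactly when $R(\bU)=0$. This proves (i).

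If $[G,G]$ has a proper subgroup of finite index, divide $G$ by its normal core. The quotient is finite, and some half twist survives in it. Proposition \ref{upper} gives a non-zero finite module over $R^+$, and hence over $R(\bU)$. This proves (ii).

\smallskip

\noindent{\bf Conjugation.}
All the varieties above are obtained by algebraic operations: Albanese maps, fibers, finite quotients, resolutions, linear systems, configuration spaces, square roots of line bundles, and maximal abelian covers. The rules assigning the weights are algebraic too. So is the description of (R1) and (R2) by germs in the proof of Lemma \ref{projective}. All of this commutes with $\tau$.

It remains to make the choices for $\bU$ and $\bU^\tau$ at once. Where an integer has to be large, take it large enough for both. Where a parameter has to lie in a non-empty Zariski open set $O$ for $\bU$, and in $O'$ for $\bU^\tau$, take it in $O\cap\tau^{-1}(O')$. Then $S^\tau$ is a result of the construction for $\bU^\tau$. If $\bU$ is defined over $\Qbar$, all parameters can be taken in $\Qbar$, since such points are Zariski dense.

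\smallskip

\noindent{\bf Effectivity.}
Over $\Qbar$, semialgebraic triangulation \cite{bpr} computes presentations of fundamental groups, the maps induced by morphisms, and the loops of germs. At each stage we enumerate the possible choices over $\Qbar$ and test them in parallel until one is certified.

Conditions such as smoothness, transversality, the type of a singularity and the vanishing of $b_1$ are decidable. An Albanese map is recognized by its effect on $H_1$, and a finite cover by its subgroup. The remaining conditions are the existence of the homomorphism $\pi\longrightarrow\pi^+$ taking meridians to meridians as in Lemma \ref{alb}, and the isomorphism in Lemma \ref{surface}. These concern finitely presented groups, and when true they have finite certificates. Since valid choices exist, every search stops. \qed

\section{Complex Surfaces}

\subsection{Colorings}
Both applications have the following form. Let $X$ be a smooth projective surface with contractible universal cover $\widetilde X$, and let $D\subset X$ be a curve. Assume that the irreducible components of the inverse image of $D$ in $\widetilde X$ are smooth. We call them {\it lines}. Let $K$ be the kernel of $\pi_1(X\setminus D)\longrightarrow\pi_1(X)$. It is the fundamental group of the complement of the lines, and it is generated by their meridians.

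We take $U=(X\setminus D)\times\C^*$ and $e=d$ prime to $6$. Let $w$ be the generator of $\pi_1(\C^*)$. Every loop at infinity lies in the normal subgroup $K\times\langle w\rangle$ of $\pi_1(U)$. Fix a primitive $d$-th root of unity $\xi\in\overline\F_3$. A {\it coloring} is a function $c$ from the set of lines to $\Z/d$. Using linking numbers with the lines, it defines a character $\chi_c$ of $K\times\langle w\rangle$ which sends $w$ to $\xi$ and each meridian of a line $\ell$ to $\xi^{c(\ell)}$.

\begin{lemma}\label{color}
Suppose that $\chi_c$ equals $1$ on all $\pi_1(U)$-conjugates of the elements of $\cA$, and differs from $1$ on all conjugates of the elements of $\cB$. Then $R(\bU)\neq0$.
\end{lemma}

\begin{proof}
Induce $\chi_c$ to $\pi_1(U)$. An element of $K\times\langle w\rangle$ acts diagonally on the induced module, and its eigenvalues are the values of $\chi_c$ on its conjugates. These are $d$-th roots of unity, and $\nu$ vanishes at all of them except $1$. So the induced module is an $R(\bU)$-module.
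\end{proof}

\subsection{Ball Quotients}
Let $\zeta=e^{2\pi\sqrt{-1}/5}$ and $\rho=2\cos(\pi/5)=(1+\sqrt5)/2$. Consider the Hermitian form on $\Z[\zeta]^3$ with matrix
$$
\begin{pmatrix}2&0&-\rho\\0&2&-\rho\\-\rho&-\rho&2\end{pmatrix}.
$$
Its determinant is $8-4\rho^2$. The form has signature $(2,1)$, and it becomes positive definite when $\sqrt5$ is replaced by $-\sqrt5$. Its unitary group therefore projects to a cocompact lattice $\Gamma\subset{\rm PU}(2,1)$, acting on the complex ball $\Ball$.

The lattice contains the reflections $r_1,r_2,r_3$ of order two in the basis vectors. They satisfy
\begin{equation}\label{cox}
(r_1r_2)^2=(r_2r_3)^5=(r_3r_1)^5=1.
\end{equation}
Their mirrors $\ell_1,\ell_2,\ell_3$ are complex geodesics. In the real hyperbolic plane inside $\Ball$, they cut out a compact triangle $\mathsf T$ with angles $\pi/2,\pi/5,\pi/5$.

Recall two facts about complex geodesics meeting at Hermitian angle $\vartheta\in(0,\pi/2]$. The product of their reflections has eigenvalues $e^{\pm2\vartheta\sqrt{-1}}$ on the tangent space at the common point. Real geodesic rays from that point, one in each complex geodesic, make an angle at least $\vartheta$.

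Choose torsion-free normal subgroups $\Gamma_1\supset\Gamma_2\supset\cdots$ of finite index in $\Gamma$, such that every finite index subgroup contains one of them. The surfaces $X_k=\Ball/\Gamma_k$ are rigid \cite{cv}, so they and their automorphisms are defined over $\Qbar$. The image $C_i$ of $\ell_i$ in $X_k$ is a component of the fixed locus of $r_i$. Thus it is a smooth projective curve. Let $D=C_1\cup C_2\cup C_3$, and let $p_{ij}$ be the image of $\ell_i\cap\ell_j$.

Only finitely many elements of $\Gamma$ fix a point of $\mathsf T$. Take $k$ so large that they are distinct modulo $\Gamma_k$. Every line over $C_i$ is the mirror of an element of $r_i\Gamma_k$. So $\ell_1,\ell_2,\ell_3$ are the only lines meeting $\mathsf T$, and the $p_{ij}$ are three distinct ordinary double points of $D$.

Define $\bU$ by $X=X_k$, $d=e=5$ and $\cB=\{w\}$. The set $\cA$ consists of three germs, centered at $p_{12}$, $p_{23}$ and $p_{31}$. The germ at $p_{ij}$ has order of contact $1$ with $C_i$ and $4$ with $C_j$. Its $\C^*$-coordinate is constant in the first two cases, and has a simple zero in the third.

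\begin{lemma}\label{zero}
$R(\bU)=0$.
\end{lemma}

\begin{proof}
Place the base point in the interior of $\mathsf T$. Paths in this interior give well-defined meridians $x_1,x_2,x_3$ of the three sides. At the vertex $\ell_i\cap\ell_j$, the elements $x_i,x_j$ are the standard generators of the local group $\Z^2$. So in $\pi(\bU)$ we have
$$
x_i^5=1,\qquad x_1x_2^4=x_2x_3^4=x_3x_1^4w=1 .
$$
Hence $x_1=x_2=x_3$ and $w=1$. Then $\nu(w)=5$ is a unit of $\F_3$.
\end{proof}

Now let $\tau$ be an automorphism of $\C$ with $\tau(\sqrt5)=-\sqrt5$, so that $\tau(\zeta)=\zeta^{\pm2}$. We show that conjugation by $\tau$ breaks the triangle open.

The surface $X_k^\tau$ has ample canonical bundle and $c_1^2=3c_2$. By Yau's theorem \cite{yau}, it is again a ball quotient, and its automorphisms are isometries. So $C_i^\tau$ is totally geodesic. The lines over it are complex geodesics, and the reflections in them lift $r_i^\tau$. The eigenvalues of $r_i^\tau r_j^\tau$ at $p_{ij}^\tau$ are the conjugates of the original ones. Therefore the Hermitian angles at $p_{12}^\tau,p_{23}^\tau,p_{31}^\tau$ are
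$$
\pi/2,\qquad 2\pi/5,\qquad 2\pi/5 .
$$
Call the points of the universal cover lying over the $p_{ij}^\tau$ {\it special}. Let $\iota_k$ be the injectivity radius of $X_k^\tau$. The Galois covers $X_k^\tau\longrightarrow X_1^\tau$ are cofinal among finite \'etale covers, and the lattice $\pi_1(X_1^\tau)$ is residually finite. Hence $\iota_k\longrightarrow\infty$.

\begin{lemma}\label{far}
Distinct special points $q,q'$ on a line $\ell$ satisfy $\dist(q,q')\geq\iota_k/5$.
\end{lemma}

\begin{proof}
Suppose not. A non-trivial deck transformation moves every point by at least $2\iota_k$. So $q$ and $q'$ lie over different points of $X_k^\tau$. Let $\ell'\ni q$ and $\ell''\ni q'$ be the other lines through them. The three lines lie over the three different curves $C_i^\tau$.

Let $r',r''$ be the reflections in $\ell',\ell''$, and let $m\in\{2,5\}$ be the corresponding exponent in \eqref{cox}. Then $(r'r'')^m$ is a deck transformation. It moves $q$ by at most $2m\dist(q,q')<2\iota_k$, so it is trivial. Thus $r'$ and $r''$ generate a finite group, which fixes a point $q''$. The lines $\ell'$ and $\ell''$ meet at $q''$ with Hermitian angle at least $\pi/m$.

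The geodesic triangle $qq'q''$ has its sides in $\ell,\ell',\ell''$, and its vertices are distinct. Its angle sum is at least $2\pi/5+2\pi/5+\pi/2$ if $m=2$, and at least $\pi/2+2\pi/5+\pi/5$ if $m=5$. Both numbers exceed $\pi$. This is impossible in a simply connected manifold of negative curvature.
\end{proof}

\begin{lemma}\label{nonzero}
For large $k$, we have $R(\bU^\tau)\neq0$.
\end{lemma}

\begin{proof}
Form the graph whose vertices are the lines, with one edge for each special point, joining the two lines through it. A cycle in this graph gives a closed geodesic polygon in the ball. Its angles are at least $2\pi/5$, and its sides have length at least $\iota_k/5$ by Lemma \ref{far}. The curvature of the ball is bounded above by a negative constant. So a broken geodesic with angles at least $2\pi/5$ and sufficiently long sides is a quasi-geodesic, and cannot close up (see \cite[III.H.1]{bh}). For large $k$ the graph is therefore a forest.

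Orders of contact are preserved by $\tau$. Hence the conditions of Lemma \ref{color} for $\cA^\tau$ just prescribe the difference of the two colors along each edge of the graph. On a forest they can be met. The condition for $\cB^\tau=\{w\}$ holds because $\xi\neq1$.
\end{proof}

We can now prove the first main theorem.

\begin{theorem}\label{main1}
Let $\tau$ be an automorphism of $\C$ with $\tau(\sqrt5)=-\sqrt5$. There is a simply connected smooth projective surface $S$, defined over a number field, such that $\pi_1(S^\tau)$ is infinite.
\end{theorem}

\begin{proof}
Apply Proposition \ref{tech} to $\bU$ and $\tau$, with $k$ large. By Lemmas \ref{zero} and \ref{nonzero}, $\pi_1(S)$ is trivial and $\pi_1(S^\tau)$ is not. The two groups have the same profinite completion. So $\pi_1(S^\tau)$ has no non-trivial finite quotient, and it is infinite.
\end{proof}

\subsection{Abelian Surfaces}
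A {\it puzzle} consists of integers $N\geq2$ and $q\geq1$, a finite set $\Sigma$, and subsets $\cS_{i,j}\subset\Sigma^N$ which depend only on $(i,j)\in\Z^2$ modulo $q$. A {\it solution} is a function $\Phi:\{0,\ldots,N-1\}\times\Z\longrightarrow\Sigma$ such that
$$
\big(\Phi(n,i+jn)\big)_{0\leq n<N}\in\cS_{i,j}\qquad\text{for all }i,j\in\Z .
$$
It is {\it periodic} if it is periodic in the second variable.

\begin{theorem}[Greenfeld--Tao, {\cite[Corollary 2.7 and Theorem 3.2]{gt}}]\label{sudoku}
No algorithm decides whether a puzzle has a solution.
\end{theorem}

In \cite{gt} there is a single rule $\cS\subset\Sigma^N$ and an initial condition. The latter asks for permutations $\sigma_n$ of $\Z/q$ such that all pairs $(\sigma_n(m),\Phi(n,m))$ lie in a given subset of $\Z/q\times\Sigma$. Each of the finitely many choices of permutations gives a puzzle in our sense, so their theorem implies the statement above.

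We attach a datum to a puzzle. Choose distinct primes $d_0,\ldots,d_{N-1}$ greater than $3$ and than $|\Sigma|$, and let $d$ be their product. Embed $\Sigma$ in each $\Z/d_n$. Then $\cS_{i,j}\subset\prod\Z/d_n=\Z/d$. Let $e_n\in\{1,\ldots,d-1\}$ be congruent to $1$ modulo $d_n$ and to $0$ modulo the other primes.

Put $\cO=\Z[\sqrt{-1}]$, $E=\C/q\cO$ and $X=E\times E$. Let $D$ be the image of the lines
$$
\ell_{n,\lambda}=\{(x,y)\in\C^2:x+ny=\lambda\},\qquad 0\leq n<N,\quad\lambda\in\cO .
$$
We call $n$ the {\it slope} of $\ell_{n,\lambda}$. At a singular point $P$ of $D$, let $g_P$ be the loop of a general straight germ through $P$. It is central in the local fundamental group of $X\setminus D$. It is also the product of standard generators $x_{P,n}$ of that group, one meridian for each branch. For $k\geq1$, the element $x_{P,n}g_P^k$ is the loop of a germ having contact $k+1$ with the branch of slope $n$ and contact $k$ with the others.

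Let $\cA$ consist of the germs $x_{P,n}g_P^{d-e_n}$, for all singular points $P$ and all branches through $P$. Let $\cB$ consist of the germs $w^{d/d_n}$, together with the germs $g_Pw^{d-s}$, where $P$ is the image of a point $(\lambda,\lambda')\in\cO^2$ and $s\in\{0,\ldots,d-1\}$ does not lie in $\cS_{\Re\lambda,\Re\lambda'}$. With $e=d$, this defines a datum $\bU$ over $\Qbar$, computable from the puzzle.

\begin{lemma}\label{commute}
In $\pi(\bU)$, every meridian of slope $n$ has order dividing $d_n$, and any two meridians of different slopes commute.
\end{lemma}

\begin{proof}
The relations give $x_{P,n}=g_P^{e_n}$. Every component of $D$ contains a singular point, so the first claim follows. We also see that all the local groups have abelian image.

Let $C$ be a component of $D$ of slope $n$. It is a fiber of the map $f_n:X\longrightarrow E$ given by $x+ny$. Let $O$ be the inverse image of a small disk around $f_n(C)$. Then $O\setminus D$ is the union of local pieces at the singular points on $C$ and of a trivial punctured disk bundle over the rest of $C$. The meridian $x$ of $C$ is central in the group of the bundle. Each local piece meets the bundle in a connected set carrying $x$. By van Kampen's theorem, $x$ centralizes the image of $\pi_1(O\setminus D)$ in $\pi(\bU)$.

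Now $O\setminus D$ contains a general fiber of $f_n$ on $X\setminus D$. The image of the fundamental group of this fiber is normal, and it contains all meridians of other slopes. So $x$ and all its conjugates commute with them.
\end{proof}

\begin{prop}\label{puzzle}
The ring $R(\bU)$ is non-zero if and only if the puzzle has a solution. If $R(\bU)$ has a non-zero finite module, the puzzle has a periodic solution.
\end{prop}

\begin{proof}
Given a solution $\Phi$, put $c(\ell_{n,\lambda})=e_n\Phi(n,\Re\lambda)$. A conjugate of $g_P$ belongs to a lift of $P$ to $\C^2$. On it, $\chi_c$ takes the value $\xi^{s'}$, where $s'$ is the sum of the colors of the lines through that lift. The color of the line of slope $n$ is then $e_ns'$, so $\chi_c$ kills the conjugates of $\cA$. If the lift is $(\lambda,\lambda')\in\cO^2$, then $s'\in\cS_{\Re\lambda,\Re\lambda'}$. So $\chi_c$ differs from $1$ on the conjugates of $\cB$. Lemma \ref{color} gives $R(\bU)\neq0$.

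Conversely, take a non-zero $R(\bU)$-module and extend scalars to $\overline\F_3$. Let $V$ be a non-zero eigenspace of the central element $w$. Since $\nu(w^{d/d_n})=0$ for all $n$, the eigenvalue is a primitive $d$-th root of unity, which we again call $\xi$. Let $A$ be the algebra of operators on $V$ generated by $K$, and let $\overline A$ be its quotient by a maximal two-sided ideal.

A meridian of $\ell_{n,m}$, with $m\in\Z$, has spectral idempotents for the eigenvalues $\xi^{e_nc}$, where $0\leq c<d_n$. Their sum is $1$. Define $\Phi(n,m)$ to be the least $c$ whose idempotent is non-zero in $\overline A$. This does not depend on the meridian, because all meridians of one line are conjugate in $K$.

Let $\overline A_n\subset\overline A$ be generated by the meridians of slope $n$. These subalgebras generate $\overline A$, and they commute with each other by Lemma \ref{commute}. If $a\in\overline A_0\cdots\overline A_{n-1}$ and $a'\in\overline A_n$ satisfy $aa'=0$, it follows that $a\overline Aa'=0$. As $\overline A$ is simple, $a=0$ or $a'=0$. By induction, a product of non-zero elements, one from each $\overline A_n$, is non-zero.

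Apply this to the chosen idempotents of the local meridians at a point $(i,j)\in\Z^2$. Their product is a non-zero operator on $V$. On its image, the corresponding conjugate $g$ of $g_P$ acts as $\xi^s$, where $s=(\Phi(n,i+jn))_n\in\Z/d$. So $\nu(gw^{d-s})$ acts there as $d\neq0$. By the definition of $\cB$, this forces $s\in\cS_{i,j}$. Thus $\Phi$ takes values in $\Sigma$ and is a solution.

If the original module is finite, a finite index subgroup of $\pi_1(U)$ acts trivially on $V$. Some element of it maps to a translation $(r,0)\in\pi_1(X)$ with $r$ a positive integer. This element conjugates meridians of $\ell_{n,m}$ to meridians of $\ell_{n,m+r}$. Hence $\Phi$ has period $r$.
\end{proof}

This leads to the second main theorem.

\begin{theorem}\label{main2}
There is an algorithm which takes a puzzle and produces a smooth projective surface $S$ over $\Qbar$, with trivial algebraic fundamental group, such that $S$ is simply connected if and only if the puzzle has no solution. Hence simple connectivity of such surfaces is undecidable.
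\end{theorem}

\begin{proof}
We first recall Wang's argument. By compactness, a puzzle without solutions has a finite obstruction. If every solvable puzzle had a periodic solution, one could decide solvability by searching for both. By Theorem \ref{sudoku}, there is therefore a solvable puzzle without periodic solutions. Fix one.

Given any puzzle, form its product with the fixed one. That is, equalize the two values of $N$ by adding unconstrained columns, use pairs of symbols, and impose the two sets of rules separately. The product is solvable exactly when the given puzzle is, and it has no periodic solution. Now apply Propositions \ref{puzzle} and \ref{tech}.
\end{proof}

\section{Further Consequences}

\subsection{The Homeomorphism Problem}

\begin{theorem}\label{homeo}
No algorithm decides whether two smooth projective surfaces over $\Qbar$ are homeomorphic. No algorithm decides whether two smooth projective threefolds over $\Qbar$ are diffeomorphic.
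\end{theorem}

\begin{proof}
Let $S$ be a surface from Theorem \ref{main2}. Compute its geometric genus $p_g$, and take a simply connected elliptic surface $S'$ over $\Qbar$ with the same $p_g$. Blow up each surface at least once, so that the second Betti numbers become equal. The two intersection forms are then odd, indefinite and unimodular, with the same rank and with $b_2^+=2p_g+1$. So they are isomorphic.

Closed simply connected smooth $4$-manifolds with isomorphic intersection forms are homeomorphic \cite{freedman} and $h$-cobordant \cite{wall}. Hence the two blown-up surfaces are homeomorphic exactly when $S$ is simply connected. By the $h$-cobordism theorem, this is also exactly when their products with $\PP^1$ are diffeomorphic.
\end{proof}

\subsection{3-Manifold Groups and Quasi-isometries}
The surfaces of Theorem \ref{main1} are isomorphic as abstract schemes, yet one has compact universal cover and the other does not. Thus even the coarsest quasi-isometry invariant of a K\"ahler group, its finiteness, depends on the embedding of the field of definition. The same applies to the class of 3-manifold groups studied in \cite{bms}.

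\begin{cor}
Each of the following properties of $\pi_1(S)$, for smooth projective surfaces $S$ over $\Qbar$, is undecidable and fails to be invariant under conjugation: being finite, being residually finite, being linear, and being the fundamental group of a closed $3$-manifold.
\end{cor}

\begin{proof}
The trivial group has all four properties. For a finitely generated group, each of them implies residual finiteness. This is Malcev's theorem for linear groups, and follows from \cite{hempel} and geometrization for $3$-manifold groups. So for the groups in Theorems \ref{main1} and \ref{main2}, which have no non-trivial finite quotient, each property is equivalent to triviality.
\end{proof}

\subsection{Generalizations and Questions}
Theorem \ref{main1} applies to automorphisms that move $\sqrt5$, because they change the angles of a triangle. Complex conjugation, on the other hand, preserves the topology of every variety.

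\begin{qn}
Let $\tau\in{\rm Gal}(\Qbar/\Q)$ be different from the identity and from complex conjugation. Is there a simply connected smooth projective surface $S$ over $\Qbar$ such that $S^\tau$ is not simply connected?
\end{qn}

The surfaces of Theorem \ref{main2} have no non-trivial connected finite covers. So the algebraic version of that theorem is left open.

\begin{qn}
Is it decidable whether a smooth projective surface over $\Qbar$ has trivial algebraic fundamental group?
\end{qn}

\begin{thebibliography}{ABCKT96}

\bibitem[ABCKT96]{abckt}
J.~Amor\'os, M.~Burger, K.~Corlette, D.~Kotschick and D.~Toledo.
\newblock Fundamental groups of compact K\"ahler manifolds.
\newblock Math. Surveys Monogr. 44, Amer. Math. Soc., 1996.

\bibitem[AF19]{af}
J.~Aramayona and L.~Funar.
\newblock Quotients of the mapping class group by power subgroups.
{\em Bull. London Math. Soc.} \textbf{51} (2019), 385--398.

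\bibitem[As78]{assion}
J.~Assion.
\newblock Einige endliche Faktorgruppen der Zopfgruppen.
{\em Math. Z.} \textbf{163} (1978), 291--302.

\bibitem[BPR06]{bpr}
S.~Basu, R.~Pollack and M.-F.~Roy.
\newblock Algorithms in real algebraic geometry, 2nd edition.
\newblock Springer, 2006.

\bibitem[BMS12]{bms}
I.~Biswas, M.~Mj and H.~Seshadri.
\newblock Three manifold groups, K\"ahler groups and complex surfaces.
{\em Commun. Contemp. Math.} \textbf{14} (2012), 1250038.

\bibitem[BK98]{bk}
F.~Bogomolov and L.~Katzarkov.
\newblock Complex projective surfaces and infinite groups.
{\em Geom. Funct. Anal.} \textbf{8} (1998), 243--272.

\bibitem[BH99]{bh}
M.~Bridson and A.~Haefliger.
\newblock Metric spaces of non-positive curvature.
\newblock Springer, 1999.

\bibitem[CV60]{cv}
E.~Calabi and E.~Vesentini.
\newblock On compact, locally symmetric K\"ahler manifolds.
{\em Ann. of Math.} \textbf{71} (1960), 472--507.

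\bibitem[Del71]{deligne}
P.~Deligne.
\newblock Th\'eorie de Hodge II.
{\em Publ. Math. IHES} \textbf{40} (1971), 5--57.

\bibitem[EF21]{ef}
P.~Eyssidieux and L.~Funar.
\newblock Orbifold K\"ahler groups related to mapping class groups.
\newblock {\em arXiv:2112.06726}, 2021.

\bibitem[FM12]{fm}
B.~Farb and D.~Margalit.
\newblock A primer on mapping class groups.
\newblock Princeton Univ. Press, 2012.

\bibitem[Fre82]{freedman}
M.~Freedman.
\newblock The topology of four-dimensional manifolds.
{\em J. Differential Geom.} \textbf{17} (1982), 357--453.

\bibitem[GM88]{gm}
M.~Goresky and R.~MacPherson.
\newblock Stratified Morse theory.
\newblock Springer, 1988.

\bibitem[GT23]{gt}
R.~Greenfeld and T.~Tao.
\newblock Undecidability of translational monotilings.
\newblock {\em arXiv:2309.09504}, 2023.

\bibitem[Hem87]{hempel}
J.~Hempel.
\newblock Residual finiteness for 3-manifolds,
\newblock in: Combinatorial group theory and topology, Ann. of Math. Studies 111, pp. 379--396, Princeton Univ. Press, 1987.

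\bibitem[HW26]{hw}
W.~Hu and P.~Wu.
\newblock Projective surfaces with infinite fundamental group and trivial profinite completion.
\newblock {\em preprint, arXiv:2611.17847}, 2026.

\bibitem[KK14]{kk}
M.~Kapovich and J.~Koll\'ar.
\newblock Fundamental groups of links of isolated singularities.
{\em J. Amer. Math. Soc.} \textbf{27} (2014), 929--952.

\bibitem[Knu83]{knudsen}
F.~Knudsen.
\newblock The projectivity of the moduli space of stable curves II.
{\em Math. Scand.} \textbf{52} (1983), 161--199.

\bibitem[Koi60]{koizumi}
S.~Koizumi.
\newblock On Albanese varieties.
{\em Illinois J. Math.} \textbf{4} (1960), 358--366.

\bibitem[Mar58]{markov}
A.~A.~Markov.
\newblock The insolubility of the problem of homeomorphy.
{\em Dokl. Akad. Nauk SSSR} \textbf{121} (1958), 218--220.

\bibitem[MS10]{ms}
J.~S.~Milne and J.~Suh.
\newblock Nonhomeomorphic conjugates of connected Shimura varieties.
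{\em Amer. J. Math.} \textbf{132} (2010), 731--750.

\bibitem[Ser64]{serre}
J.-P.~Serre.
\newblock Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes.
{\em C. R. Acad. Sci. Paris} \textbf{258} (1964), 4194--4196.

\bibitem[Slo20]{slofstra}
W.~Slofstra.
\newblock Tsirelson's problem and an embedding theorem for groups arising from non-local games.
{\em J. Amer. Math. Soc.} \textbf{33} (2020), 1--56.

\bibitem[Tol93]{toledo}
D.~Toledo.
\newblock Projective varieties with non-residually finite fundamental group.
{\em Publ. Math. IHES} \textbf{77} (1993), 103--119.

\bibitem[Wal64]{wall}
C.~T.~C.~Wall.
\newblock On simply-connected 4-manifolds.
{\em J. London Math. Soc.} \textbf{39} (1964), 141--149.

\bibitem[Yau77]{yau}
S.-T.~Yau.
\newblock Calabi's conjecture and some new results in algebraic geometry.
{\em Proc. Nat. Acad. Sci. U.S.A.} \textbf{74} (1977), 1798--1799.

\end{thebibliography}
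\end{document}
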